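\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\dec[2]{#1\langle #2\rangle}

\begin{document}

\begin{center}
{\bf\Large Finitary isomorphism theorems for Markov flows\\ and for skew products with rotations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\it Key words}: Finitary isomorphism, Bernoulli flow, Special flow, Compact group extension, Entropy.

\noindent{\it Mathematics Subject Classification} (2020): 37A35, 37A10, 60K15.

\begin{center}{\bf Abstract}\end{center}
Let $X$ and $X'$ be weakly mixing special flows over finite Markov chains, under roof functions that depend on finitely many coordinates. We prove that if their entropies are equal, then they are finitarily isomorphic: they are conjugate by a measure preserving homeomorphism between invariant sets of full measure. This is the Keane--Smorodinsky theorem for flows. We also prove that the skew products of Adler and Shields are finitarily isomorphic to Bernoulli shifts. No Diophantine condition is needed. The main tools are a relative finitary isomorphism theorem and a way of locating one flow with respect to another by reports of increasing accuracy.

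\section{Introduction}

Let $(V,E)$ be a finite strongly connected directed graph, possibly with loops and multiple edges. Give each edge $e$ a length $r(e)>0$ and a probability $p(e)>0$, so that the probabilities of the edges leaving any vertex add up to one. The {\it Markov flow} $X$ attached to these data is the special flow under $r$ over the stationary Markov chain of edges. Chains with finite memory, and roofs depending on finitely many coordinates, take this form after recoding.

We view a point of $X$ as a tiling of $\R$ by the edges of a bi-infinite path, the tile $e$ having length $r(e)$. The flow acts by translation. The endpoints of the tiles are called {\it arrivals}, and each of them carries a vertex. Two tilings are close if, after a small translation, they agree on a large interval around $0$. If $\pi$ is the stationary law on $E$, the entropy of the flow is
$$
h(X)=\frac{-\sum_e\pi(e)\log p(e)}{\sum_e\pi(e)r(e)}\,.
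$$
It vanishes only when the graph is a single cycle. The flow is weakly mixing exactly when the lengths of the closed paths generate a dense subgroup of $\R$. The simplest example is Totoki's flow \cite{To}, which has one vertex and two loops of incommensurable lengths.

Following Denker and Keane \cite{DK}, we call an isomorphism of flows, or of transformations, {\it finitary} if it restricts to a homeomorphism between invariant sets of full measure. For shifts, this says that each output symbol can be read from a finite piece of the input, and conversely. For Markov flows, a finite piece of one tiling determines the other on a given interval, up to a translation as small as we please.

Keane and Smorodinsky proved that entropy classifies Bernoulli shifts \cite{KS1}, and mixing Markov shifts \cite{KS2}, up to finitary isomorphism. Adler and Marcus \cite{AM} proved a sharper result for measures of maximal entropy. In continuous time, weakly mixing Markov flows of equal entropy are measurably isomorphic, by the work of Ornstein \cite{O1,O2} and Ratner \cite{Ra}. A finitary version does not follow formally, and Gabor \cite{Ga} showed that several theorems of Ornstein theory are false in the finitary category. Finitary isomorphisms of flows were constructed for Poisson processes, Markov jump processes, reflected Brownian motions and nonsingular renewal processes \cite{SW,So,KoS,Sp1}. All these flows have infinite entropy. To our knowledge, the question for Markov flows was open, even for two Totoki flows.

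The marker method of \cite{KS1} starts by lining up markers in the two processes. This is impossible for two flows whose lengths are rationally independent, because no distance between arrivals of the first flow is a distance between arrivals of the second. We shall instead let the two flows run independently, and show that their product can be described from either side.

Section \ref{results} contains the statements, whose proofs are completed in Section \ref{proofs}. In Section \ref{prob} we study extensions obtained by attaching independent symbols to the points of a point process, and we show that they are classified by their relative entropy. The main step is in Section \ref{absorb}: after a small amount of randomness is added, the product of two weakly mixing Markov flows is such an extension of each of them. Section \ref{additional} treats time-$t$ maps, products and factors. The appendix deals with flows that are not weakly mixing.

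We write $\cong$ for finitary isomorphism. An isomorphism between two extensions of a system $Y$ is {\it over $Y$} if it commutes with the projections onto $Y$.

\section{Finitary isomorphism theorems}\label{results}

\subsection{Markov flows}

\begin{thm}\label{main}
Two weakly mixing Markov flows with the same entropy are finitarily isomorphic.
\end{thm}

\begin{rem}
The measure of maximal entropy of a special flow over an irreducible shift of finite type, under a locally constant roof, is of the above form. So Theorem \ref{main} applies to these measures in the weakly mixing case. This includes geodesic flows of finite metric graphs.
\end{rem}

The theorem leads to a classification of all Markov flows.

\begin{coro}\label{class}
Two Markov flows are finitarily isomorphic if and only if they are measurably isomorphic.
\end{coro}

\begin{proof}
Isomorphic flows have the same entropy and the same eigenvalues. If they are weakly mixing, Theorem \ref{main} applies. Otherwise, by the appendix, each is the suspension of a mixing Markov shift under a constant roof. The eigenvalues determine this constant. The two shifts then have the same entropy, and we conclude by \cite{KS2}.
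\end{proof}

Our proof uses the fact that different paths can have exactly the same length. It does not cover H\"older roofs and general Gibbs measures, so the corresponding question for Anosov flows is not answered here.

\subsection{Skew products with rotations}

Let $\sigma$ be the Bernoulli shift defined by a finite vector $p=(p_c)$ of at least two positive probabilities. Let $G$ be a compact connected metrizable group with its Haar measure, and choose $g_c\in G$ for each letter $c$. Put
$$
S(\omega,\theta)=(\sigma\omega,\theta g_{\omega_0})\,.
$$

\begin{thm}\label{skew}
Assume that $S$ is weakly mixing, and that $G$ is abelian or $p$ is uniform. Then $S$ is finitarily isomorphic to $\sigma$.
\end{thm}

When $G$ is the circle, $S$ is weakly mixing as soon as two of the rotations differ by an irrational angle. Adler and Shields \cite{AS} proved the Bernoulli property for skew products of this kind. Rudolph \cite{Ru} extended it to all weakly mixing isometric extensions of Bernoulli shifts, and one-sided isomorphisms were studied in \cite{Pa,HR}. These results concern measurable isomorphisms. We borrow from \cite{AS} the idea of recoding a long block according to the position in the fibre. The additional work consists in making the code continuous almost everywhere in both directions.

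\section{Probabilistic results}\label{prob}

\subsection{Clocks and decorations}

By a {\it system} we mean a continuous flow $(T_t)$ on a Borel subset $X$ of a Polish space, with an ergodic invariant probability. Invariant null sets are discarded when convenient, and continuity is always meant after doing so.

A {\it clock} assigns to $x\in X$ a nonempty locally finite set $A(x)\subset\R$, with $A(T_tx)=A(x)-t$ and with finite intensity $\lambda(A)$. We require continuity: if $x_n\to x$ and $I$ is a bounded interval whose endpoints are not in $A(x)$, then $A(x_n)\cap I$ eventually has as many points as $A(x)\cap I$, and these points converge.

A {\it mark} on $A$ is a function $f(x,a)$, $a\in A(x)$, such that $f(T_tx,a-t)=f(x,a)$, and $f(x_n,a_n)\to f(x,a)$ whenever $x_n\to x$ and $a_n\to a$. It is {\it discrete} if its values lie in a countable set with the discrete topology. A terminating procedure that reads discrete marks produces a discrete mark. The procedure may also compare continuous real quantities, provided that almost surely there are no ties.

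We call $X$ {\it rich} if some clock has a real mark such that, for each $u\in\R$, almost surely no point has the value $u$. A Markov flow of positive entropy is rich: at each arrival, use the future path as the digits of a real number. Any system with a finitary factor map onto a rich system is rich.

Let $A$ be a clock with a discrete mark $\tau$, called the {\it type}. For each value of $\tau$, let $q_\tau$ be a probability on a finite set. The associated {\it decoration} of $X$ is obtained by attaching to each point of $A(x)$ a symbol of law $q_\tau$, independently given $x$. A sequence converges in this extension if it converges in $X$ and the symbols at corresponding points eventually agree. The extension is ergodic. By the formulas of Abramov and Abramov--Rokhlin, its entropy is $h(X)+s$, where
$$
s=\sum_\tau\lambda_\tau H(q_\tau)\,,
$$
$\lambda_\tau$ is the intensity of the points of type $\tau$, and $H$ is Shannon entropy. We call $s$ the {\it rate} of the decoration.

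A {\it tower} over $X$ is a finite or infinite sequence $X=X_0,X_1,\dots$ in which each $X_j$ is a decoration of $X_{j-1}$. Its {\it limit} is the inverse limit, with the inverse limit topology. Its rate is the sum of the rates.

\begin{thm}\label{relative}
Let $X$ be rich. The limits of two towers over $X$ with the same finite rate are finitarily isomorphic over $X$.
\end{thm}

We write $X[s]$ for the limit of any tower of rate $s$. Thus $X[0]\cong X$ and $X[s][t]\cong X[s+t]$. A finitary isomorphism $X\cong X'$ lifts to $X[s]\cong X'[s]$.

We shall deduce Theorem \ref{relative} from the theorem of \cite{KS1}: two Bernoulli shifts on finite alphabets with equal entropy are finitarily isomorphic. See \cite{Sp2} for a related reduction to independent processes. The matching in the next lemma goes back to Meshalkin \cite{Me}.

\begin{lem}\label{match}
{\rm (i)} Let $A$ be a clock on a rich system, and let $(\lambda_i)$ be a finite or countable family of positive numbers with sum $\lambda(A)$. Some discrete mark splits $A$ into clocks $A_i$ of intensities $\lambda_i$.

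{\rm (ii)} Two clocks $A,B$ of equal intensity admit an equivariant bijection which is continuous together with its inverse.
\end{lem}

\begin{proof}
By Fubini's theorem, any two clocks become almost surely disjoint when one of them is translated by a suitable constant.

(i) Make the clock in the definition of richness disjoint from $A$, and give each point of $A$ the real mark of the next point of that clock. This is a mark on $A$ whose Palm law has no atom. Cut its range at the appropriate quantiles.

(ii) Make $A$ and $B$ disjoint. Match $a\in A$ with the first $b>a$ such that $[a,b]$ contains equally many points of $A$ and of $B$, if there is one. This is the usual matching of parentheses, so no unmatched point of $A$ precedes an unmatched point of $B$. The matched points of $A$ and of $B$ have equal intensities, and hence so do the unmatched points. If this last intensity were positive, both unmatched sets would be unbounded in both directions by ergodicity, which is impossible. So all points are matched. Each partner is found from the order of finitely many distinct points, which gives continuity.
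\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
All isomorphisms in this proof are over the base. Write $\dec As$ for a decoration of rate $s$ on $A$ with a single type, and use $+$ for conditionally independent decorations. Applying \cite{KS1} along $A$ shows that $\dec As$ depends only on $A$ and $s$, and that
\begin{equation}\label{sum}
\dec As+\dec At\cong\dec A{s+t}\,.
\end{equation}
Moving the symbols along a matching gives $\dec As\cong\dec Bs$ when $\lambda(A)=\lambda(B)$.

Next, let $\lambda(B)=\kappa\lambda(A)$ with $0<\kappa<1$, and put $c=\lambda(A)H(\kappa,1-\kappa)$. Then
\begin{equation}\label{cat}
\dec Ac+\dec Bs\cong\dec A{c+s}\,.
\end{equation}
Indeed, realize $\dec Ac$ by coins with probability $\kappa$ of heads. The heads form a clock of intensity $\lambda(B)$ on this extension. Match $B$ with it, and move the symbols of $\dec Bs$ to the heads. Given the base, the points of $A$ now carry independent and identically distributed symbols, of total rate $c+s$.

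We claim that on a rich system
\begin{equation}\label{any}
\dec Bs\cong\dec As\qquad\text{for all clocks $A,B$ and all $s>0$.}
\end{equation}
We may assume that $\lambda(A)<\lambda(B)$. Split $B$ into $B_0,B_1,\dots,B_n$, where $\lambda(B_0)=\lambda(A)$ and the other parts have a common intensity $\kappa\lambda(A)$. The symbols on $B_0$ become $\dec A{s_0}$, with $s_0=s\lambda(A)/\lambda(B)$. For $n$ large, $\kappa<1$ and $\lambda(A)H(\kappa,1-\kappa)<s_0$. By \eqref{sum} and \eqref{cat}, the symbols on $B_1,\dots,B_n$ can then be transferred to $A$ one part at a time. This proves \eqref{any}.

Consider now a tower with rates $s_j$ and total rate $s$. Stages of rate zero are trivial, and we omit them. Fix a clock $A$ on $X$ and a finite probability vector $q$ with $\lambda(A)H(q)=s$. Split $A$ into clocks $A_j$ of intensities $\lambda(A)s_j/s$. Suppose first that each stage has a single type. By \eqref{any}, applied on $X_{j-1}$,
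\begin{equation}\label{stage}
X_j\cong\big(X_{j-1}\text{ with independent symbols of law $q$ on $A_j$}\big)
\end{equation}
over $X_{j-1}$. By induction we obtain compatible isomorphisms between $X_j$ and the decoration of $X$ on $A_1\cup\dots\cup A_j$. They induce a finitary isomorphism of the inverse limits. The second limit is $\dec As$, also topologically, because a bounded interval contains finitely many points of $A$ and the index $j$ is a discrete mark.

For the same reason, a general decoration is the limit of a tower with one stage for each type. It is therefore isomorphic to a decoration with a single type. Hence \eqref{stage} holds for every tower, and its limit is again isomorphic to $\dec As$.
\end{proof}

\subsection{A stopping rule}

In the next lemma, the law of the report is exactly independent of the starting point. The price is a small error in the reported time. We put $b=\max_e r(e)$.

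\begin{lem}\label{stop}
Consider a weakly mixing Markov flow, and let $0<\delta<\min_e r(e)$. There exist a finite set $\cA\subset V\times[0,b)$, a probability $\nu$ on $\cA$ and a number $D>0$ with the following property. Start the chain at any vertex at time $0$, and let $t\ge D$. Then there is a randomized rule which stops at the first or second arrival in $[t,\infty)$ and issues a report $(v,y)\in\cA$, using only the path up to the stop, such that
\begin{enumerate}
\item the report has law $\nu$;
\item the chain stops at the vertex $v$, at a time within $3\delta$ of $t+y$.
\end{enumerate}
\end{lem}

The proof uses an elementary transport lemma.

\begin{lem}\label{transport}
Let $\nu$ give positive mass to every vertex of a finite connected graph. If $\nu'$ and $\nu''$ are close enough to $\nu$ and have equal total mass, then $\nu'$ can be carried to $\nu''$ with no mass moving by more than one edge. If the values of $\nu'$ and $\nu''$ are multiples of $1/N$, so are the masses moved.
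\end{lem}

\begin{proof}
Each edge of a spanning tree divides the vertices into two sets. Send across this edge the excess of $\nu'$ over $\nu''$ on one side. These amounts tend to zero as $\nu',\nu''\to\nu$. So the total leaving a vertex can be taken from the mass initially there.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stop}]
The chain is nonarithmetic. By the Markov renewal theorem \cite[Chapter VII]{As}, the vertex and the overshoot of the first arrival in $[t,\infty)$ converge in law as $t\to\infty$, for every initial vertex. The limit has density
$$
(v,y)\longmapsto\frac{\sum_{e\text{ ending at }v}\pi(e){\bf 1}_{0\le y<r(e)}}{\sum_e\pi(e)r(e)}\,.
$$
It is positive exactly for $y\in[0,b_v)$, where $b_v$ is the largest length of an edge ending at $v$. Divide each $\{v\}\times[0,b_v)$ into intervals of length at most $\delta$, which we call cells. Let $\cA$ be the set of their left endpoints, and let $\nu$ give their limiting masses. All these masses are positive.

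We first adjust the law of the vertex. Let $\rho$ be this law at the first arrival in $[t,\infty)$, and let $\bar\rho$ be its limit. Let $m_v$ be the probability that this arrival is at $v$ with overshoot less than $\delta$. It has a positive limit. The transition matrix $P$ of the vertices is irreducible. So the map $z\mapsto zP-z$ is onto the vectors of sum zero, and its kernel contains a positive vector. We can therefore solve
$$
zP-z=\bar\rho-\rho\,,\qquad z\ge0\,,
$$
with $z\to0$ as $t\to\infty$. For $t$ large, $z_v\le m_v$ for all $v$. If the first arrival is at $v$ with overshoot less than $\delta$, take one more edge with probability $z_v/m_v$. In all other cases, stop at once. The vertex at the stop has law $\rho-z+zP=\bar\rho$.

If we stop at $v$, the overshoot lies in $[0,b_v+\delta)$. Count the values beyond $b_v$ in the last cell. The law of the cell tends to $\nu$, and it has the same vertex marginal as $\nu$. Apply Lemma \ref{transport} to the cells of each vertex. For $t$ large, we obtain the law $\nu$ by moving at random by at most one cell. Report the left endpoint of the resulting cell. It is within $3\delta$ of the overshoot.
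\end{proof}

\section{An absorption property of Markov flows}\label{absorb}

\begin{thm}\label{abs}
Let $X$ be a weakly mixing Markov flow, and let $Y$ be a Markov flow of positive entropy. For every $s>0$,
$$
(X\times Y)[s]\cong Y[h(X)+s]\qquad\text{over }Y.
$$
\end{thm}

The rate $s$ will be supplied by the flows themselves, through the following lemma.

\begin{lem}\label{blocks}
Let $X$ be a Markov flow of positive entropy, and let $\varepsilon>0$. Then $X$ is finitarily isomorphic to a decoration of a Markov flow $R$ with $h(R)<\varepsilon$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{abs}]
The product $X\times Y$ is ergodic and rich. We shall construct a decoration $Z$ of $X\times Y$, of rate $s'<s$, which is also the limit of a tower over $Y$. Entropy passes to inverse limits, so this tower has rate $h(Z)-h(Y)=h(X)+s'$. Theorem \ref{relative} then gives $(X\times Y)[s']\cong Y[h(X)+s']$ over $Y$, and it remains to add a decoration of rate $s-s'$. Below, the lengths $r$, the constant $b$ and the word ``arrival'' refer to $X$.

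\medskip\noindent{\it Step 1. Windows.}
Choose positive numbers $\delta_j$, $j\ge1$, with
$$
10\delta_1<\min r\,,\qquad 5\delta_{j+1}\le\delta_j\,,\qquad \delta_{j+1}/\delta_j\to0\,.
$$
Let $\cA_j,\nu_j,D_j$ be given by Lemma \ref{stop} for $\delta_j$. Increase the $D_j$ so that $3b\le D_1<D_2<\cdots$ and
\begin{equation}\label{small}
\sum_j\frac{\log(2|\cA_j|)}{D_j}<s\,.
\end{equation}
Since $h(Y)>0$, some edge of $Y$ is missed by some cycle. The starting points of its tiles form a clock with unbounded gaps. Remove a length $3b$ from both ends of each gap. The remaining interval $W=[\alpha_W,\beta_W]$ is a {\it window of level $j$} if
$$
D_j\le\beta_W-\alpha_W-b<D_{j+1}\,.
$$
Shorter gaps are ignored. The windows of level $j$ have intensity at most $1/D_j$. Lengths of windows and distances between them are computed from finite words of $Y$, so they are discrete marks.

Almost surely, the levels are unbounded in both directions. The {\it parent} of $W$ is the last preceding window of strictly higher level. Each window has finitely many descendants, because they all precede the next window of at least its level.

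\medskip\noindent{\it Step 2. Reports.}
Give the windows independent uniform variables $U_W$. Let $W$ have level $j$, and let $e$ be a real number with $|e|\le5\delta_{j+1}$. We {\it process $W$ with offset $e$} as follows. Let $\eta_W$ be the first arrival such that $\eta_W+e\ge\alpha_W$, and put
$$
k_W=\Big\lfloor\frac{\eta_W+e-\alpha_W}{\delta_j}\Big\rfloor\,,\qquad
t_W=\beta_W-\alpha_W-k_W\delta_j\ge D_j\,.
$$
Apply Lemma \ref{stop}, with $t=t_W$ and with $U_W$ as the source of randomness, to the path starting at $\eta_W$. The rule stops at an arrival $\xi_W$ and issues a report $a_W=(v_W,y_W)$. The reported position of $\xi_W$ is $\beta_W+y_W$. Its {\it error} $e_W=\beta_W+y_W-\xi_W$ satisfies
\begin{equation}\label{error}
|e_W|\le3\delta_j+|\alpha_W+k_W\delta_j-\eta_W|\le4\delta_j+|e|\le5\delta_j\,.
\end{equation}

We want to process each window with the error of its parent as offset. By \eqref{error} this offset is admissible, but the recursion has to be started.

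Call $W$ {\it safe} if no arrival lies within $5\delta_{j+1}$ of a point $\alpha_W+k\delta_j$ with $0\le k\le2b/\delta_j$. For a safe window, $\eta_W$ and $k_W$ are the same for all admissible offsets. So it can be processed without knowing the error of its parent. Since $X$ is stationary and independent of $Y$, the probability given $Y$ that a window of level $j$ is unsafe is $O(\delta_{j+1}/\delta_j)$. The levels of the successive ancestors of a window tend to infinity. Hence, almost surely, every window has a safe ancestor, and the recursion has a unique solution.

Whether $W$ is safe is known before time $\xi_W$. Therefore, given $Y$, the arrival $\xi_W$ is a randomized stopping time. Both $a_W$ and $e_W$ are determined by the path up to $\xi_W$ and by the variables $U_{W'}$ with $W'$ not later than $W$.

Let $Z$ be the system which records $X$, $Y$ and, for each window, its report and one bit saying whether the rule took an additional edge.

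\medskip\noindent{\it Step 3. $Z$ is a decoration of $X\times Y$.}
Join each unsafe window to its parent. The resulting clusters are finite, and each has one safe window, its root. Ties in the definition of safety have probability zero. So the left endpoints of the roots form a clock on $X\times Y$, and the cluster of a root is a discrete mark.

Define the type of a root $W$ to consist of
\begin{itemize}
\item the lengths, levels and relative positions of the windows in its cluster;
\item the integer $k_W$;
\item the word of $X$ from $\eta_W$ to the first arrival at least $3b$ beyond the cluster.
\end{itemize}
This is a discrete mark. If $W'$ is the parent of $W''$ and $\eta$ is an arrival after $\xi_{W'}$, then
\begin{equation}\label{discrete}
\eta+e_{W'}-\alpha_{W''}=(\eta-\xi_{W'})+(\beta_{W'}-\alpha_{W''})+y_{W'}\,,
\end{equation}
and $\eta-\xi_{W'}$ is the length of a word. Thus all the processing in a cluster can be carried out from its type and its variables $U$. Different clusters use different variables.

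It follows that $Z$ is a decoration of $X\times Y$, the symbol at a root being the list of reports and bits of its cluster. A window of level $j$ contributes at most $\log(2|\cA_j|)$ to the entropy of this list. By \eqref{small}, the rate $s'$ is less than $s$.

\medskip\noindent{\it Step 4. A tower over $Y$.}
Let $W^-$ be the window just before $W$, and let $\zeta_W$ be the first arrival with $\zeta_W+e_{W^-}\ge\alpha_W-2b$. Consecutive windows are at distance at least $6b$, and $10\delta_1<b$. So $\xi_{W^-}<\zeta_W<\eta_W$.

The word from $\zeta_W$ to $\xi_W$, together with the bit of $W$, is the {\it content} $c_W$. The word from $\xi_{W^-}$ to $\zeta_W$ is the {\it link} $l_{W^-}$. The path of $X$ is the concatenation of the contents and the links.

Let $W^*$ be the parent of $W$. Let $\sigma_W$ be the pair formed by the vertex at $\zeta_W$ and the number $\zeta_W+e_{W^*}-\alpha_W$. By \eqref{discrete}:
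\begin{itemize}
\item[$(*)$] $\sigma_W$ is a function of $a_{W^*}$, of the distance from $W^*$ to $W$, and of the links and contents between them. All these contents have level at most that of $W$.
\end{itemize}

Condition on $Y$, and let $W$ have level $j$. We apply the strong Markov property three times. At $\zeta_W$, it shows that the law of $(c_W,a_W)$ given the past depends only on $\sigma_W$ and on the length of $W$. At $\eta_W$, it shows with Lemma \ref{stop} that the marginal law of $a_W$ is $\nu_j$. At $\xi_W$, it shows that the law of $l_W$ given the past depends only on $a_W$ and on the distance to the next window.

Divide $[0,1]$ into intervals whose lengths are the conditional probabilities of the possible contents given $(\sigma_W,a_W)$. Using fresh randomness, draw $\Theta_W$ uniformly in the interval of the actual content. Then
\begin{equation}\label{sample}
c_W=\Phi_W(\sigma_W,a_W,\Theta_W)\,,
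\end{equation}
where $\Phi_W$ depends only on the length of $W$. Given the past at $\zeta_W$, including the variables $U$ and $\Theta$ of the earlier windows, $\Theta_W$ is uniform and independent of $(a_W,l_W)$. Moreover, the law of $(a_W,l_W)$ does not depend on that past. Hence, given $Y$, all the pairs $(a_W,l_W)$ and all the variables $\Theta_W$ are mutually independent.

Let $Z_0$ record $Y$ and all reports and links. We have just shown that it is a decoration of $Y$. Let $Z_j$ record, in addition, the contents of level at most $j$.

The windows of level $j$ lying between two consecutive windows of higher level form a finite group with a common parent. By $(*)$ and \eqref{sample}, their contents are computed from left to right. The computation uses their variables $\Theta_W$ and a finite list of discrete data of $Z_{j-1}$, read between the two higher windows. By induction, $Z_{j-1}$ is a function of $Z_0$ and of the variables $\Theta_W$ of level less than $j$. So the groups are independent given $Z_{j-1}$, with laws determined by these lists. This says that $Z_j$ is a decoration of $Z_{j-1}$, on the clock of windows of level greater than $j$.

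\medskip\noindent{\it Step 5. $Z$ is the limit of this tower.}
Starting from the root of a cluster, finitely many discrete data of $Z$ locate the arrivals $\xi_W$ in that cluster. The links and contents are then found by adding lengths. So each map $Z\to Z_j$ is continuous.

Conversely, let $z_n,z\in Z$ be such that the images of $z_n$ converge to those of $z$ in every $Z_j$. Fix $j$ and a bounded interval $I$. In $z$, choose a window $W$ of level at least $j$ well to the left of $I$, and a window $W'$ well to the right of $I$. There are finitely many windows from $W$ to $W'$, so their levels are bounded. For $n$ large, the corresponding windows of $z_n$ have the same levels, reports, links and contents, and their positions converge. By \eqref{error}, the two tilings in $X$ then agree on $I$ up to a translation of size at most $10\delta_j+o(1)$. Since $j$ and $I$ are arbitrary, $z_n\to z$.

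Thus the map from $Z$ to the inverse limit is injective, and its inverse is continuous. This completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{blocks}]
Let $\gamma,\gamma'$ be distinct first return loops at a vertex $v$. Let $w=\gamma^i\gamma'\gamma'$ with $i\ge1$, and let $m$ be its number of edges. No proper prefix of $w$ is also a suffix. Indeed, such a word would begin and end at $v$, and so would consist of whole loops, which is impossible. Hence occurrences of $w$ do not overlap.

Starting from an arrival, cut the path into {\it blocks}: a block ends as soon as it has $w$ as a suffix or has $2m$ edges. Each block has between $m$ and $2m$ edges.

Any parsing started before an occurrence of $ww$ has a cut at the end of that occurrence. If no cut falls strictly inside the first $w$, there is a cut at its end, and the second $w$ is a block. If a cut does fall inside the first $w$, the next block ends exactly at the end of the second $w$, because occurrences do not overlap.

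So the parsings started at the ends of the occurrences of $ww$ are consistent, and they define a clock. Its points are determined by the past. By the strong Markov property, the blocks form a stationary Markov chain. Its graph is strongly connected, since every occurrence of $ww$ gives a cut at $v$. Thus $X$ is finitarily isomorphic to the Markov flow whose edges are the blocks.

Merge the blocks which have the same endpoints and use each edge equally often, adding their probabilities. Merged blocks have equal lengths, so we obtain a Markov flow $R$. Given $R$, the blocks are independent, and so $X$ is a decoration of $R$. Finally,
$$
h(R)\le\frac{\log|V|+|E|\log(2m+1)}{m\min r}\,,
$$
which tends to zero as $i\to\infty$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{skew}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that, for weakly mixing Markov flows $X$ and $Y$,
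\begin{equation}\label{key}
h(Y)<h(X)\quad\Longrightarrow\quad X\cong Y[h(X)-h(Y)]\,.
\end{equation}
By Lemma \ref{blocks}, $X$ is a decoration of a Markov flow $R$ such that $s=h(X)-h(Y)-h(R)$ is positive. Being a factor of $X$, the flow $R$ is weakly mixing. In particular, both $R$ and $Y$ have positive entropy. Apply Theorem \ref{abs} twice, exchanging their roles:
$$
X\cong R[h(Y)+s]\cong(Y\times R)[s]\cong Y[h(R)+s]\,.
$$
This is \eqref{key}.

Now let $X$ and $X'$ have the same entropy $h$. Let $Y$ be obtained from $X$ by doubling all lengths. By \eqref{key}, both flows are finitarily isomorphic to $Y[h/2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{skew}]
Let $X$ and $X_G$ be the suspensions of $\sigma$ and $S$ under the roof $1$. In $X_G$, each arrival carries an element of $G$, which is multiplied on the right by $g_u=g_{u_1}\cdots g_{u_n}$ along a word $u$. Fix a bi-invariant metric $d$ on $G$.

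Call two of the letters $0$ and $1$, and cut into blocks as in Lemma \ref{blocks}, with $w=011$. Let $R$ record the letter counts of the blocks, and let $Y$ record only their lengths. Then $h(Y)>0$. Also $h(R)<h(X)$, because $100000$ and $000001$ are both blocks.

If $p$ is uniform, put $M=X$. Otherwise $G$ is abelian, so that $g_u$ depends only on the letter counts, and we put $M=R$. In both cases $M$ is a decoration of $Y$, and its group extension $M_G$ is well defined. As for any compact group extension, $h(M_G)=h(M)$. We shall prove that
\begin{equation}\label{group}
M_G[s']\cong Y[h(M)-h(Y)+s']\qquad\text{over }Y
\end{equation}
for arbitrarily small $s'\ge0$, and for $s'=0$ if $p$ is uniform.

This implies the theorem. In the uniform case, $X_G\cong Y[h(X)-h(Y)]\cong X$. In the other case, $X_G\cong R_G[s]$ with $s=h(X)-h(R)>0$. We take $s'<s$, add a decoration of rate $s-s'$, and reach the same conclusion. The isomorphism is over $Y$, so it preserves the position of the arrivals modulo one. It therefore restricts to a finitary isomorphism between $S$ and $\sigma$.

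\medskip\noindent{\it Equidistribution.}
Let $\mu$ be the law of $g_u$ for a block $u$ conditioned to have length $6$. We claim that $\mu^{*k}$ converges weakly to Haar measure. Let $\rho$ be a nontrivial irreducible unitary representation, of dimension $n$. It suffices to show that $\int\rho\,d\mu^{*n}$ has norm less than one.

If not, there is a unit vector $f$ such that $\rho(g_u)f$ is the same for all concatenations $u$ of $n$ blocks of length $6$. These include all words of length $6n$ with at most one letter other than $0$. Hence, for every letter $c$,
$$
\rho(g_c)\rho(g_0)^if=\rho(g_0)^{i+1}f\qquad(0\le i<6n)\,.
$$
The span of the vectors $\rho(g_0)^if$, $i<n$, is invariant under $\rho(g_0)$, and all the $\rho(g_c)$ agree on it. So they have a common eigenvector $f'$ with a common eigenvalue. The nonzero coordinates of $\rho(\theta)f'$ are then eigenfunctions of $S$ with mean zero. This contradicts weak mixing, and proves the claim.

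\medskip\noindent{\it The reporting rule.}
Given $\delta>0$, partition $G$ into finitely many cells of positive measure, null boundary and diameter at most $\delta$. Choose a point in each cell, and let $\cA$ be the set of these points. Join two cells if their closures meet. This graph is connected because $G$ is.

Let $u$ consist of $k$ independent blocks of length $6$. As $k\to\infty$, the law of the cell of $\theta_0g_u$ tends to the law induced by Haar measure, for each $\theta_0\in\cA$. Take as a target the law obtained from one fixed $\theta_0$. By Lemma \ref{transport}, for $k$ at least some $D$ we can issue a report $a\in\cA$ such that
$$
d(a,\theta_0g_u)\le2\delta\,,\qquad\text{and the law of $a$ does not depend on $\theta_0$.}
$$
If $p$ is uniform, then $u$ is uniform on a finite set. The last assertion of Lemma \ref{transport} then lets us take $a$ to be a function of $(\theta_0,u)$.

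\medskip\noindent{\it Proof of \eqref{group}.}
We follow the five steps of the proof of Theorem \ref{abs}, with this rule in place of Lemma \ref{stop}.

For Step 1, choose $\delta_j$ and its partition successively. Let $\Delta_j(\theta)$ be the distance from $\theta$ to the complement of its cell. This function is continuous and almost everywhere positive. Choose $\delta_{j+1}\le\delta_j/5$ so that $\{\Delta_j\le5\delta_{j+1}\}$ has measure at most $1/j$ and $\{\Delta_j=5\delta_{j+1}\}$ is null. Choose increasing $D_j$ so that the sum in \eqref{small} is as small as desired. A window of level $j$ is now a maximal run of $k$ blocks of length $6$, with $D_j\le k<D_{j+1}$.

For Step 2, let $\theta_W$ and $\theta'_W$ be the group elements at the beginning and the end of $W$. To process $W$ with offset $e\in G$, take for $\theta_0$ the chosen point in the cell of $e\theta_W$, and issue the report $a_W$. The error $e_W=a_W(\theta'_W)^{-1}$ satisfies
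$$
d(e_W,1)\le3\delta_j+d(e,1)\le5\delta_j\qquad\text{if } d(e,1)\le5\delta_{j+1}\,.
$$
Call $W$ safe if $\Delta_j(\theta_W)>5\delta_{j+1}$. The offset then has no effect. Given $Y$, the element $\theta_W$ has Haar law, so every window has a safe ancestor. We can therefore process each window with the error of its parent.

In Step 3, the identity \eqref{discrete} is replaced by $e_{W^*}\theta_W=a_{W^*}g_u$, where $u$ is the word between the parent $W^*$ and $W$. The type of a root consists of the cell of $\theta_W$, the windows of its cluster and the word of $M$ spanning them. So the reports form a decoration $Z$ of $M_G$ of arbitrarily small rate $s'$. This rate is zero when the rule is deterministic.

In Step 4, the content of a window is its word in $M$, and its link is the word up to the next window. We put $\sigma_W=e_{W^*}\theta_W$. Property $(*)$ follows from the identity just given. Given $Y$, the blocks are independent, and the law of $a_W$ given the past depends only on the length of $W$. So \eqref{sample} and the independence statement after it hold, and they yield a tower over $Y$.

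In Step 5, the contents and links determine the word of $M$. A report of level $j$ then determines the group elements after it within $5\delta_j$. Hence $Z$ is the limit of the tower, and \eqref{group} follows from Theorem \ref{relative}.
\end{proof}

\section{Additional results for Markov flows}\label{additional}

Let $X$ be a weakly mixing Markov flow, of entropy $h$. Theorem \ref{abs} has two further consequences.

\begin{enumerate}
\item {\bf Time-$t$ maps.} {\it For every $t>0$, the time-$t$ map of $X$ is finitarily isomorphic to a Bernoulli shift.}

Let $C$ be the translation flow on $\R/t\Z$. Take $R$ from Lemma \ref{blocks}, and let $Y$ be the suspension of a nontrivial Bernoulli shift under the roof $t$. Choose them so that $s=h-h(R)-h(Y)>0$. Since $R\times Y$ is a decoration of the rich system $R\times C$, we have, over $C$,
$$
X\times C\cong(R\times C)[h(Y)+s]\cong(R\times Y)[s]\cong Y[h(R)+s]\,.
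$$
Realize the last decoration by independent symbols on the arrivals of $Y$. It is then the suspension of a Bernoulli shift under the roof $t$. Restrict the isomorphism to the fibres over $0\in C$.

\item {\bf Products and factors.} {\it If $X'$ and $X''$ are weakly mixing Markov flows with $h(X')+h(X'')=h$, then $X\cong X'\times X''$.}

Write $X''\cong R[s]$ with $s>0$, by Lemma \ref{blocks}. Theorem \ref{abs} and \eqref{key} give
$$
X'\times X''\cong(X'\times R)[s]\cong R[h-h(R)]\cong X\,.
$$
Rescaling the lengths produces any positive entropy. So every weakly mixing Markov flow of entropy less than $h$ is a finitary factor of $X$, with an independent complement.
\end{enumerate}

\section{Appendix}

We justify the description of Markov flows that are not weakly mixing, used in Corollary \ref{class}. Suppose that the lengths of the closed paths generate $c\Z$. There is then a map $\psi:V\to\R/c\Z$ which increases by $r(e)$ along each edge $e$. After adding a constant, we may assume that $\psi$ never vanishes.

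In a given tiling, the class of $t-\psi(v)$ modulo $c$ is the same for every arrival $t$, where $v$ is the vertex at $t$. This class is a grid of step $c$. It contains no arrival, and it depends continuously and equivariantly on the tiling. The pieces of the tiling between consecutive grid points, including the names of the partial tiles, take finitely many values. They form a stationary irreducible Markov chain. A closed path of length $nc$ gives a closed path of $n$ steps in this chain, so the chain is aperiodic. The flow is its suspension under the roof $c$, and its group of eigenfrequencies is $c^{-1}\Z$.

\end{document}
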